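\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcounter{intro}
\newtheorem{theo}[intro]{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\let\eps=\varepsilon
\let\vp=\varphi
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ima}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[QALE manifolds with holonomy $G_2$]{QALE manifolds with holonomy $G_2$ and their $L^2$ cohomology}
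\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many QALE manifolds whose holonomy group is exactly $G_2$. We compute their $L^2$ cohomology and show that the range of $d$ is almost closed in the sense of G.~Carron. This last property is what allows us to control the new metrics at infinity.
\end{abstract}
\maketitle

\section{Introduction}

The $L^2$ harmonic forms of a complete Riemannian manifold $M$ represent its reduced $L^2$ cohomology
$$\HH^k(M)=Z^k(M)/B^k(M).$$
Here $Z^k(M)$ is the space of closed $L^2$ forms of degree $k$, and $B^k(M)$ is the $L^2$ closure of $dC_0^\infty$. A form in $B^k(M)$ need not have a primitive in $L^2$, and one has to find out how fast a primitive must grow. This information is needed to compute $\HH^k(M)$. We use it here in a nonlinear problem, the construction of metrics with exceptional holonomy.

Dualities in string theory and M-theory have directed much of the work on $L^2$ cohomology towards complete manifolds with special holonomy; see N.~Hitchin \cite{Hi} and T.~Hausel, E.~Hunsicker and R.~Mazzeo \cite{HHM}. An important class consists of the quasi-asymptotically locally Euclidean (QALE) manifolds of D.~Joyce. They are modelled at infinity on a quotient $\R^n/\Gamma$ whose singularities need not be isolated. Joyce proved that a crepant resolution $Y$ of $\C^n/G$, with $G\subset\SU(n)$, has a Ricci-flat QALE K\"ahler metric as soon as it has some QALE K\"ahler metric \cite[Theorem 9.3.3]{J}. This gives many examples with holonomy $\SU(n)$ or $\Sp(n/2)$. When the singular strata of $\C^n/G$ meet only at the origin, G.~Carron \cite{Ca} showed that
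\begin{equation}\label{carron}
\HH^k(Y)\simeq\ima\big(H^k_c(Y)\to H^k(Y)\big).
\end{equation}
The analysis on such spaces has since been developed by A.~Degeratu and R.~Mazzeo \cite{DM}, and by C.~Kottke and F.~Rochon, who obtained \eqref{carron} for the reduced Hilbert schemes of points of $\C^2$ \cite{KR}. Calabi--Yau metrics asymptotic to more general singular cones are constructed in \cite{CDR,CCR}.

These existence theorems rest on the complex Monge--Amp\`ere equation, which has no counterpart for $G_2$. The QALE spaces used in \cite[Chapter 11]{J} to resolve flat $G_2$-orbifolds are products of a Euclidean space with a Calabi--Yau manifold, or free quotients of such products. To our knowledge, the literature contains no QALE manifold with holonomy $G_2$. The complete metrics with holonomy $G_2$ and Euclidean volume growth that appear there are the asymptotically conical ones of R.~Bryant and S.~Salamon \cite{BS} and of L.~Foscolo, M.~Haskins and J.~Nordstr\"om \cite{FHN}. They are obtained from ordinary differential equations, and their cones are not flat.

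We show that QALE manifolds with holonomy $G_2$ exist. Let $(X,\omega_1,\omega_2,\omega_3)$ be a simply connected hyperk\"ahler ALE $4$-manifold \cite{Kr}, asymptotic to $\R^4/\Gamma_0$. Suppose that $K=\{1,\iota_1,\iota_2,\iota_3\}\simeq\Z_2^2$ acts isometrically on $X$, with
$$\iota_a^*\omega_a=\omega_a,\qquad \iota_a^*\omega_b=-\omega_b\quad(b\ne a).$$
Let $\Sigma_a$ be the fixed set of $\iota_a$. We make two assumptions.
\begin{itemize}
\item[(H1)] In an ALE chart, $K$ acts as $\Gamma/\Gamma_0$, where $\Gamma\subset\SO(4)$ is a finite group acting freely on $\bS^3$.
\item[(H2)] No point of $X$ is fixed by all of $K$.
\end{itemize}
We let $\iota_a$ act on $\R^3$ by the half-turn about the $a$-th axis. Then $\Gamma$ acts on $\R^7=\R^3\oplus\R^4$ as a subgroup of $G_2$. Here is our main result.

\begin{theo}\label{main}
Under {\rm (H1)} and {\rm (H2)}, the orbifold $(\R^3\times X)/K$ has a resolution $M$ which carries a torsion-free $G_2$-structure whose metric is complete and QALE, asymptotic to $\R^7/\Gamma$. If at least two of the sets $\Sigma_a$ are nonempty, then $M$ is simply connected and its holonomy group is $G_2$.
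\end{theo}

The hypotheses can be met with Gibbons--Hawking spaces. Let $\mathbf H$ be the quaternions and let $Q_8=\{\pm1,\pm i,\pm j,\pm k\}$. For odd $m$, let $\Gamma_m=Q_8\times\Z_m$ act on $\R^7=\ima\mathbf H\oplus\mathbf H$ by
$$(t,y)\longmapsto(qt\bar q,\ qy\zeta),\qquad q\in Q_8,\quad\zeta\in\C,\ \zeta^m=1 .$$

\begin{cor}\label{examples}
Let $m\ge3$ be odd and let $1\le n\le(m-1)/2$. There is a simply connected QALE manifold $M_{m,n}$ with holonomy $G_2$, asymptotic to $\R^7/\Gamma_m$, whose nonzero Betti numbers are
$$b_0=1,\qquad b_2=\frac{m-1}2+2n,\qquad b_4=n+1 .$$
\end{cor}

These manifolds have Euclidean volume growth, and no two of them are homotopy equivalent. In particular, the number of topological types with holonomy $G_2$ sharing one flat cone can be arbitrarily large. In contrast with crepant resolutions, the group does not determine the Betti numbers.

At infinity $M$ has three kinds of regions. In a generic direction it is asymptotically flat. Along a generic ray of $\R^3$ it is asymptotic to $\R^3\times X$. Along the $a$-th axis it is asymptotic to $\R\times Y_a$, where $Y_a$ is a QALE Calabi--Yau threefold resolving $(X\times\C)/\iota_a$. The convergence holds with all derivatives, at a rate $r^{-\delta}$, where $r$ is comparable to one plus the distance to a point (Definition \ref{qale}). Our exponent $\delta>0$ is not explicit, and we do not claim the sharper rates that Joyce obtains in the K\"ahler case.

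The rate comes from the next theorem. In the language of \cite{Ca}, it says that the $L^2$ cohomology vanishes and that the range of $d$ is \emph{almost closed} with respect to the weight $r^{-2}$.

\begin{theo}\label{L2}
Let $M$ be as in Theorem \ref{main}. Every closed $L^2$ form $\alpha$ on $M$ can be written $\alpha=d\beta$ with $\|r^{-1}\beta\|_{L^2}\le C\|\alpha\|_{L^2}$. Consequently, in every degree,
$$\HH^k(M)=\ima\big(H^k_c(M)\to H^k(M)\big)=\{0\}.$$
\end{theo}

Thus \eqref{carron} remains true for these manifolds. On an asymptotically conical $7$-manifold one would have $\HH^3\simeq H^3_c$ \cite{HHM}, whereas here $\dim H^3_c(M_{m,n})=n+1$.

The closest earlier construction is that of D.~Joyce and S.~Karigiannis \cite{JK}, who resolve compact $G_2$-orbifolds with families of Eguchi--Hanson spaces. We take from \cite[\S7]{JK} the ideas of resolving in several stages and of dividing a product with a hyperk\"ahler surface by $\Z_2^2$. Our singular set, however, is a union of infinite cylinders. A gluing error that is constant along them is not in $L^2$, however small it is. We therefore resolve each of the three parts of the singular set \emph{exactly}, by solving a Monge--Amp\`ere equation. The three equations refer to three different complex structures. We then add up the three corrections of the $3$-form, and likewise those of the $4$-form. The remaining error consists of products of two different corrections, so it decays in every direction. It is removed by a version for complete manifolds of Joyce's perturbation theorem. Sums of corrections attached to different strata also appear, for K\"ahler potentials, in \cite[Chapter 9]{J}.

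The paper is organized as follows. Section 2 contains the perturbation theorem. In Section 3 we find primitives on two model spaces. Section 4 describes $M$ and constructs the three Calabi--Yau metrics. In Section 5 we compute the ordinary and $L^2$ cohomology of $M$. The last section completes the proofs of the two theorems and treats the groups $\Gamma_m$.

\section{$L^2$ forms and $G_2$-structures}

\subsection{Notation}
We write $\|\cdot\|$ for the $L^2$ norm. We fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Let $M$ be complete and let $r\ge1$ be a proper Lipschitz function. As in \cite[\S3.1]{Ca},
\begin{equation}\label{cutoff}
r^{-1}\beta\in L^2\ \text{ and }\ d\beta\in L^2\quad\Longrightarrow\quad d\beta\in B^k(M).
\end{equation}
Indeed $d(\chi(r/R)\beta)\to d\beta$ in $L^2$ as $R\to\infty$, and the compactly supported forms $\chi(r/R)\beta$ can be mollified.

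\begin{defi}
Let $\ell$ be a positive Lipschitz function on $M$. The metric has \emph{bounded geometry at scale $\ell$} if the injectivity radius at each $x$ is at least $c\,\ell(x)$, and $|\nabla^j\mathrm{Rm}|\le C_j\ell^{-2-j}$ for all $j\geq 0$. For a tensor $T$ we then write
$$T=O(f)\qquad\text{if}\qquad \ell^j|\nabla^jT|\le C_jf\quad\text{for all }j\ge0 .$$
\end{defi}

Let $B_x$ be the ball of radius $c'\ell(x)$ about $x$, where $c'$ is a small constant. We use the scaled H\"older norms
$$|T|_{j,x}=\sum_{i\le j}\ell(x)^i\sup_{B_x}|\nabla^iT|+\ell(x)^{j+1/2}\,[\nabla^jT]_{1/2,B_x}.$$
By rescaling, interior Schauder estimates hold in these norms with uniform constants. Every weight used below varies by a bounded factor on each $B_x$.

\subsection{A perturbation theorem on complete manifolds}
A positive $3$-form $\vp$ on a $7$-manifold defines a metric and a $4$-form $\Theta(\vp)=*\vp$. It is torsion-free when $d\vp=d\Theta(\vp)=0$. The metric is then Ricci-flat, with holonomy contained in $G_2$. Let $\pi_n$ denote the projection onto the irreducible component $\Lambda^k_n$ of rank $n$. We need the following facts \cite[Chapter 10]{J}, \cite{Br2}.
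\begin{itemize}
\item The derivative of $\Theta$ at $\vp$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$.
\item $\Lambda^4_7=\Lambda^1\wedge\vp$ and $\Lambda^5_7=\Lambda^1\wedge\Theta(\vp)$.
\item Up to an overall sign, the map $\beta\mapsto*(\beta\wedge\vp)$ is $2$ on $\Lambda^2_7$ and $-1$ on $\Lambda^2_{14}$.
\item If $d\vp=0$, then $d\Theta(\vp)=\tau_2\wedge\vp$ with $\tau_2\in\Lambda^2_{14}$.
\end{itemize}
Let $\Pi$ be the orthogonal projection onto $B^3(M)$, and put
$$\|\eta\|_*=\|\eta\|+\sup_x\ \ell(x)^{7/2}|\eta|_{1,x}.$$
The next statement and its proof adapt \cite[Theorems 10.3.7 and 11.6.1]{J} to complete manifolds.

\begin{prop}\label{perturb}
Let $\vp$ be a closed positive $3$-form on $M$ whose metric is complete and has bounded geometry at a scale $\ell\ge\eps>0$. Let $\psi$ be a closed $4$-form. Assume that $\vp,\psi=O(1)$, and put $e=*(\Theta(\vp)-\psi)$. There are constants $c_0,C,C_j>0$, depending only on the constants in these hypotheses, with the following property. If $\|e\|_*\le c_0\eps^{7/2}$, there is a smooth $\eta\in B^3(M)$ such that:
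\begin{enumerate}
\item $\vp+\eta$ is positive and torsion-free, and $\|\eta\|_*\le C\|e\|_*$;
\item $\eta=\Pi(e+q)$ for a form $q$ with $|q|\le\frac14|\eta|$;
\item $\ell^j|\nabla^j\eta|(x)\le C_j\big(\ell(x)^{-7/2}\|\eta\|_{L^2(B_x)}+|e|_{j+1,x}\big)$ for all $j$ and $x$.
\end{enumerate}
\end{prop}

\begin{proof}
To a $3$-form $\eta$ we attach a function $f$ and a $1$-form $\gamma$, both linear in $\eta$, by
$$\tfrac73*\pi_1\eta=f\,\Theta(\vp),\qquad 2*\pi_7\eta=\gamma\wedge\vp .$$
By the formula for the derivative of $\Theta$,
\begin{equation}\label{defQ}
(1-f)\,\Theta(\vp+\eta)-\gamma\wedge(\vp+\eta)=\psi+*\big(e+Q(\eta)-\eta\big),
\end{equation}
where $Q$ is a smooth pointwise map, defined for small $|\eta|$ and vanishing to second order at $0$. We solve
\begin{equation}\label{fixed}
\eta=\Pi\big(e+Q(\eta)\big).
\end{equation}

If $\eta=\Pi\alpha$, then $d\eta=0$, $d^*\eta=d^*\alpha$ and $\|\eta\|\le\|\alpha\|$. The interior Schauder estimate for $d+d^*$ therefore gives $\|\Pi\alpha\|_*\le C\|\alpha\|_*$. Since $|\eta|_{1,x}\le\eps^{-7/2}\|\eta\|_*$, we also have
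$$\|Q(\eta)-Q(\eta')\|_*\le C\eps^{-7/2}\big(\|\eta\|_*+\|\eta'\|_*\big)\|\eta-\eta'\|_* $$
as long as $\eps^{-7/2}(\|\eta\|_*+\|\eta'\|_*)$ is small. For small $c_0$, the contraction principle gives a solution of \eqref{fixed} with $\|\eta\|_*\le C\|e\|_*$. It satisfies $|\eta|_{1,x}\le Cc_0$, and ii) holds with $q=Q(\eta)$.

This solution satisfies $d\eta=0$ and $d^*\eta-d^*Q(\eta)=d^*e$. This quasilinear first order system has injective symbol, being a small perturbation of $d+d^*$. By elliptic regularity $\eta$ is smooth and $\eta=O(1)$. We may then regard the system as a linear one for $\eta$, with uniformly smooth coefficients at scale $\ell$ and right hand side $d^*e$. This gives iii).

It remains to see that the closed form $\tilde\vp=\vp+\eta$ is torsion-free. Put $\tilde\psi=\Theta(\tilde\vp)$, and use from now on the metric and the projections of $\tilde\vp$. By \eqref{fixed}, both sides of \eqref{defQ} are closed. Writing $d\tilde\psi=\tau_2\wedge\tilde\vp$ and separating types, we get
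$$\pi_{14}d\gamma=(1-f)\tau_2,\qquad \pi_7d\gamma\wedge\tilde\vp=-df\wedge\tilde\psi .$$
It follows that
\begin{align*}
d(\gamma\wedge d\gamma\wedge\tilde\vp)&=\pm\big(2|\pi_7d\gamma|^2-|\pi_{14}d\gamma|^2\big)\vol,\\
d(f\,d\gamma\wedge\tilde\psi)&=\mp2|\pi_7d\gamma|^2\vol+f\,d\gamma\wedge\tau_2\wedge\tilde\vp .
\end{align*}
Multiply by $h^2$, where $h$ is Lipschitz with compact support, and integrate. With $N=\|h\,d\gamma\|$ we obtain
\begin{align*}
\|h\,\pi_{14}d\gamma\|^2&\le2\|h\,\pi_7d\gamma\|^2+C\sup|dh|\,\|\eta\|\,N,\\
\|h\,\pi_7d\gamma\|^2&\le C\sup|f|\,N^2+C\sup|dh|\,\|\eta\|\,N .
\end{align*}
As $\sup|f|\le Cc_0$ is small, this yields $N\le C\sup|dh|\,\|\eta\|$. The metric is complete, so we can let $h\to1$ with $\sup|dh|\to0$. Hence $d\gamma=0$ and $\tau_2=0$.
\end{proof}

\section{Primitives on the model spaces}

Choose a smooth $K$-invariant function $\sigma\ge1$ on $X$ with $|d\sigma|\le1$, comparable to one plus the distance to a point. We take $\sigma=1$ within distance $1$ of the sets $\Sigma_a$, which are compact by (H1). On $\R^3\times X$, with coordinates $t=(t_1,t_2,t_3)$ on the first factor, put $r=(\sigma^2+|t|^2)^{1/2}$. We use the bounded weights
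\begin{equation}\label{weights}
w=\min(r,N)^\delta,\qquad N\ge1,\quad 0\le\delta\le\tfrac14 .
\end{equation}
They satisfy $|dw|\le\delta w/r$. \emph{Constants never depend on $N$ or $\delta$.}

\subsection{Hardy inequalities}

\begin{lem}\label{product}
Let $\alpha$ be a closed $K$-invariant $L^2$ form on $\R^3\times X$. Then $\alpha=d\beta$ for a $K$-invariant $\beta$ with $\|wr^{-1}\beta\|\le4\|w\alpha\|$.
\end{lem}

\begin{proof}
Let $D=d+d^*$. We have $\Delta=D^2=-\sum\partial_{t_a}^2+\Delta_X$ with $\Delta_X\ge0$. Hardy's inequality on $\R^3$ gives
\begin{equation}\label{hardyD}
\|r^{-1}\beta\|\le2\|D\beta\|
\end{equation}
for compactly supported $\beta$. Using the cutoffs $\chi(r/R)$, this extends to all $\beta$ for which both sides are finite. In particular there are no $L^2$ harmonic forms.

Put $\beta_n=d^*(\Delta+\frac1n)^{-1}\alpha$. Then $D\beta_n=\Delta(\Delta+\frac1n)^{-1}\alpha$ tends to $\alpha$ in $L^2$. By \eqref{hardyD}, $r^{-1}\beta_n$ converges in $L^2$ to some $r^{-1}\beta$. The form $\beta$ is $K$-invariant, with $d\beta=\alpha$ and $d^*\beta=0$. Applying \eqref{hardyD} to $w\beta$ gives $\|wr^{-1}\beta\|\le2\|w\alpha\|+2\delta\|wr^{-1}\beta\|$, and the lemma follows.
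\end{proof}

On the line, with $r=(1+t^2)^{1/2}$ and $w$ as in \eqref{weights}, we have $w(t)\le s^{-1/4}w(st)$ for $0<s\le1$. Minkowski's inequality then gives
\begin{equation}\label{hardy1}
\Big\|\frac wr\int_0^th\,\Big\|\le\int_0^1s^{-1/4}\|(wh)(s\,\cdot)\|\,ds=4\|wh\| .
\end{equation}

\subsection{A K\"unneth homotopy}
The following is S.~Zucker's argument \cite{Z}; compare \cite[\S4]{Ca}.

\begin{lem}\label{kunneth}
Let $F$ be a compact Riemannian manifold with boundary. Let $\cH$ be a graded space of smooth closed forms on $F$ which maps isomorphically onto $H^*(F)$. There are operators $H$ and $P$ on the forms on $\R\times F$, of degrees $0$ and $-1$, acting on each slice $\{t\}\times F$ by a fixed $L^2$ bounded operator, such that:
\begin{enumerate}
\item $H$ is a projection onto the forms $h_0(t)+dt\wedge h_1(t)$ with $h_0(t),h_1(t)\in\cH$, and $PH=0$;
\item if $\alpha$ and $d\alpha$ are $L^2$ on bounded sets, then $dH\alpha=Hd\alpha$ and
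$$\alpha=H\alpha+dP\alpha+Pd\alpha .$$
\end{enumerate}
They commute with $t\mapsto-t$ and with the isometries of $F$ that preserve $\cH$.
\end{lem}

\begin{proof}
Hodge theory on $F$, with absolute boundary conditions, gives the harmonic projection $H_0$ and a bounded operator $P_0$ such that $dP_0+P_0d=1-H_0$ on the maximal domain of $d$. Let $H\alpha$ be the element of $\cH$ cohomologous to $H_0\alpha$. Then $Hd=0$ and $dP_0H=H-H_0$. Hence $P=P_0(1-H)$ satisfies $dP+Pd=1-H$ and $PH=0$. On $\R\times F$ set
$$H(\alpha_0+dt\wedge\alpha_1)=H\alpha_0+dt\wedge H\alpha_1,\qquad P(\alpha_0+dt\wedge\alpha_1)=P\alpha_0-dt\wedge P\alpha_1 .$$
The identities in ii) hold for smooth forms by direct computation, and in general by density.
\end{proof}

\section{The geometry of the QALE manifolds}

\subsection{QALE metrics}
The definition is by induction on the dimension, starting from a point. It follows \cite[Chapter 9]{J} and \cite[\S5]{Ca}, with any positive power allowed as the rate of convergence.

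\begin{defi}\label{qale}
Let $G\subset\mathrm O(n)$ be finite. A complete manifold $(M,g)$ with a proper continuous map $\pi:M\to\R^n/G$ is \emph{QALE, asymptotic to $\R^n/G$}, if the following holds for some $\delta>0$. Let $x\in\R^n\setminus\{0\}$, let $A$ be its stabilizer, and let $V$ be the subspace fixed by $A$. Then there is a QALE manifold $(Y,g_Y)$ asymptotic to $V^\perp/A$, and there is an $A$-invariant open cone $\cC\ni x$. Outside a bounded set, the parts of $M$ and of $V\times Y$ lying over $\cC/A$ are identified by a diffeomorphism compatible with the projections, and
$$\big|\nabla^j\big(g-(g_V+g_Y)\big)\big|\le C_j\,|\pi|^{-\delta}\,\nu^{-j}\qquad(j\ge0).$$
Here $\nu$ is one plus the distance from $\pi(\cdot)$ to the union of the origin and the singular set of $\R^n/G$.
\end{defi}

\subsection{The resolution}\label{resol}
On $\R^3\times X$ we have the torsion-free $K$-invariant $G_2$-structure
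$$\vp_0=\sum_adt_a\wedge\omega_a-dt_1\wedge dt_2\wedge dt_3,\qquad\psi_0=\Theta(\vp_0).$$
Let $(a,b,c)$ be a cyclic permutation of $(1,2,3)$ and put $\zeta=t_b-it_c$. Then $\R^3\times X=\R\times Z_a$, where $Z_a=X\times\C$ is a Calabi--Yau threefold for the forms
$$\omega=\omega_a+\tfrac i2d\zeta\wedge d\bar\zeta,\qquad\Omega=d\zeta\wedge(\omega_b+i\omega_c).$$
In these terms
\begin{equation}\label{CY}
\vp_0=dt_a\wedge\omega+\re\Omega,\qquad\psi_0=\tfrac12\omega^2-dt_a\wedge\ima\Omega .
\end{equation}

The involution $\iota_a$ of $X$ is holomorphic for the $a$-th complex structure and changes the sign of the holomorphic $2$-form. So $\Sigma_a$ is a smooth compact complex curve, possibly disconnected or empty. By (H2) the three curves are disjoint. On $Z_a$, the involution $\iota_a$ preserves $\omega$ and $\Omega$, and its fixed set is $\Sigma_a=\Sigma_a\times\{0\}$.

Let $Y_a$ be the quotient by $\iota_a$ of the blow-up of $Z_a$ along $\Sigma_a$, and let $E_a\subset Y_a$ be the exceptional divisor. It is a $\C\mathrm P^1$-bundle over $\Sigma_a$. Near a point of $\Sigma_a$, take holomorphic coordinates in which $\iota_a(z_1,z_2,z_3)=(-z_1,-z_2,z_3)$. Then
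\begin{equation}\label{coord}
(\xi_1,\xi_2,\xi_3)=(z_1^2,\ z_2/z_1,\ z_3),\qquad|\xi_2|<2,
\end{equation}
is a chart of $Y_a$ in which $E_a=\{\xi_1=0\}$. A second chart is obtained by exchanging $z_1$ and $z_2$. Thus $Y_a$ is smooth, and $\Omega$ extends to it without zeros. The involutions $\iota_b$ and $\iota_c$ both act on $\R\times Y_a$ by $(t_a,y)\mapsto(-t_a,\tau y)$, where $\tau$ is antiholomorphic.

Let $\rho_a$ be the distance to $\Sigma_a$ in $Z_a$. Fix $\rho_0<1$, much smaller than the distances between the three curves and than their normal injectivity radii. Let $U_a=\{\rho_a\le\rho_0\}\subset Z_a$, and let $F_a$ be the corresponding compact domain of $Y_a$. The tubes $\R\times U_a$ are $K$-invariant and lie at positive distance from each other. The group $K$ acts freely outside them, and $\tau$ acts freely on $F_a$.

\begin{defi}
The manifold $M$ is obtained from $\cO=(\R^3\times X)/K$ by replacing each $(\R\times U_a)/K$ with $T_a=(\R\times F_a)/(-1,\tau)$.
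\end{defi}

Indices $a$ with $\Sigma_a=\emptyset$ are omitted from all sums and minima below.

We need a retraction $p:U_a\to\Sigma_a$ which is smooth both on $Z_a$ and on $Y_a$. The quotient $X/\iota_a$ is a smooth complex surface containing $\Sigma_a$, and both $Z_a$ and $Y_a$ map holomorphically to it. We take for $p$ the composition of these maps with a smooth $K$-equivariant retraction onto $\Sigma_a$ in that surface, decreasing $\rho_0$ if necessary. For small $\eps>0$, define $\kappa_a:U_a\to U_a$ by
$$\kappa_a(x)=\exp_{p(x)}\Big(\big(1-\chi(\rho_a(x)/\eps)\big)\exp_{p(x)}^{-1}x\Big).$$
This map is equivariant. It equals $p$ where $\rho_a\le\eps$ and the identity where $\rho_a\ge2\eps$. Hence, if $\alpha$ is a smooth $\iota_a$-invariant form on $U_a$, then $\kappa_a^*\alpha$ is smooth on $F_a$.

\subsection{Three Calabi--Yau metrics}
We fix $a$ and drop it from the notation. We need a Ricci-flat metric on $Y$ with estimates that are uniform as the fibres of $E$ shrink. We obtain it by gluing, in the manner of the Kummer construction; see \cite{BM} for a noncompact instance. Put
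$$\varrho=\max(\rho,\eps),\qquad\ell=\min(\varrho,\sigma),\qquad\mu=\eps^4\varrho^{-2}(1+\varrho)^{-2}\ell^{-2}.$$

\begin{prop}\label{kahler}
For small $\eps$ there is a complete K\"ahler metric $\omega_\eps$ on $Y$ with the following properties, all constants being independent of $\eps$.
\begin{enumerate}
\item $\omega_\eps^3=\omega^3$ on $Y\setminus E$, and $\tau^*\omega_\eps=-\omega_\eps$.
\item $\omega_\eps$ has bounded geometry at scale $\ell$.
\item On $\{\rho\ge\eps\}$, the metrics $\omega_\eps$ and $\omega$ are uniformly equivalent, and $\omega_\eps-\omega=O(\mu)$.
\item For every smooth $\iota$-invariant form $\alpha$ on $U$, we have $\ell^j|\nabla^j\kappa^*\alpha|\le C_j\|\alpha\|_{C^j(U)}$ on $(F,\omega_\eps)$.
\end{enumerate}
\end{prop}

\begin{proof}
We write $dd^c=\frac i2\partial\bar\partial$. In this proof, Laplacians on functions have the sign of $\sum\partial_i^2$. By (H1), the quotient $Z/\iota$ has bounded geometry at scale $\min(\rho,\sigma)$ away from $\Sigma$.

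\smallskip\noindent
\emph{Step 1: the approximate metric.}
The Eguchi--Hanson metric on the resolution of $\C^2/\pm1$ is $dd^cf_\eps(|z|^2)$, where
$$f_\eps(s)=\eps^2\Big(\Lambda\big(s^2/\eps^4\big)+\log\big(s/\eps^2\big)\Big),\qquad\Lambda(x)=\sqrt{1+x}-\log\big(1+\sqrt{1+x}\big).$$
It has the same volume form as the flat metric. The function $g_\eps(s)=f_\eps(s)-s$ satisfies $|g_\eps^{(j)}(s)|\le C_j\eps^4s^{-1-j}$ for $s\ge c\eps^2$.

Cover $\Sigma$ by finitely many holomorphic charts $(z_1,z_2,z_3)$ as in \S\ref{resol}, indexed by $\lambda$, in which $\omega=dd^c\Phi_\lambda$ with $\Phi_\lambda$ invariant under $\iota$. Taylor expansion in $(z_1,z_2)$ gives $\Phi_\lambda=A_\lambda+s_\lambda+R_\lambda$, where
$$A_\lambda=A_\lambda^0(z_3)+\re\sum_{i,j\le2}A_\lambda^{ij}(z_3)z_iz_j,\qquad s_\lambda=\sum_{i,j\le2}s_\lambda^{ij}(z_3)z_i\bar z_j,$$
and $R_\lambda$ vanishes to order $4$ along $\Sigma$. The Hermitian form $s_\lambda$ is the metric on the normal bundle of $\Sigma$. So $s_{\lambda'}-s_\lambda$ vanishes to order $3$ along $\Sigma$, and by invariance to order $4$. In the chart \eqref{coord}, the functions $A_\lambda$ and $s_\lambda^2$ are smooth, and $s_\lambda/|\xi_1|$ is smooth and positive.

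Pull back a partition of unity of $\Sigma$ by $p$, and multiply it by a cutoff function of $\rho$. This gives functions $\chi_\lambda\ge0$ that are independent of $\eps$, smooth on both $Z$ and $Y$, and supported in the charts and in the interior of $U$. Their sum is $1$ near $\Sigma$. We arrange that $\tau$ permutes all these data, up to complex conjugation of the coordinates. Set
$$u_\lambda=g_\eps(s_\lambda)-\chi(\rho/\eps)R_\lambda,\qquad u=\sum\chi_\lambda u_\lambda,\qquad\omega'=\omega+dd^cu .$$
Then $\tau^*\omega'=-\omega'$, and $\omega'=\omega$ outside $U$. Outside any fixed neighbourhood of $\Sigma$ we have $\omega'-\omega=O(\eps^4)$.

\smallskip\noindent
\emph{Step 2: comparison with a product.}
Let $x$ lie in a small fixed neighbourhood of $E$, over the support of $\chi_\lambda$. Let $s_0$ be obtained from $s_\lambda$ by freezing its coefficients at $z_3(x)$. Let $\omega_{\rm fl}=dd^c(c_x|z_3|^2+s_0)$ be the constant form equal to $\omega$ at the point $(0,0,z_3(x))$. Then
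$$\omega_{\rm mod}=dd^c\big(c_x|z_3|^2+f_\eps(s_0)\big)$$
is the product of $\C$ with an Eguchi--Hanson space. It has bounded geometry at scale $\varrho$, and $\omega_{\rm mod}^3=\omega_{\rm fl}^3$. We make all estimates on its ball $B_x$. Where $\rho\ge\eps/2$, we may equivalently use $\omega_{\rm fl}$. Where $\rho\le3\eps$, the metric $\eps^{-2}\omega_{\rm mod}$ is uniformly smooth and nondegenerate in the coordinates
\begin{equation}\label{rescaled}
\big(\xi_1/\eps^2,\ \xi_2,\ (\xi_3-\xi_3(x))/\eps\big).
\end{equation}
In that region, a fixed smooth function on $Y$ vanishing to order $j$ along $E$ is therefore $O(\eps^{2j})$.

We claim that on overlaps $u_{\lambda'}-u_\lambda$ is smooth on $Y$, and that
\begin{equation}\label{overlap}
u_{\lambda'}-u_\lambda=O(\eps^4).
\end{equation}
Where $\rho\ge\eps/2$, this follows from the bounds on $g_\eps$, since $s_{\lambda'}-s_\lambda$, $R_\lambda$ and $R_{\lambda'}$ are $O(\varrho^4)$. Where $\rho\le\eps$, we have
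$$u_{\lambda'}-u_\lambda=\big[f_\eps(s_{\lambda'})-f_\eps(s_\lambda)\big]+\big[(A_{\lambda'}-A_\lambda)-(\Phi_{\lambda'}-\Phi_\lambda)\big].$$
The ratio $s_{\lambda'}/s_\lambda$ is smooth on $Y$ and equal to $1$ on $E$, so it is $1+O(\eps^2)$. By the formula for $f_\eps$, the first bracket is smooth and $O(\eps^4)$. The function $\Phi_{\lambda'}-\Phi_\lambda$ is locally the real part of an invariant holomorphic function, so the second bracket is smooth on $Y$. That bracket is independent of $\eps$ and bounded by $C\rho^4\le C|\xi_1|^2$. Hence it is $O(\eps^4)$, and the claim is proved.

It follows that $\omega'$ is smooth on $Y$, and that
$$\omega'=dd^c\big(A_\lambda+f_\eps(s_\lambda)+(1-\chi(\rho/\eps))R_\lambda\big)+O(\eps^4\varrho^{-2}).$$
On $B_x$ we have $s_\lambda/s_0=1+O(\varrho)$. We distinguish two regions.

Where $\rho\le3\eps$, the potential in the last display differs from that of $\omega_{\rm mod}$ by a pluriharmonic function plus $O(\eps^3)$. So $\omega'=\omega_{\rm mod}+O(\eps)$. Moreover $\omega^3/\omega_{\rm fl}^3$ is the squared modulus of an invariant holomorphic function, and it is $1+O(\eps)$.

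Where $\rho\ge2\eps$, we have
$$\omega'=\omega+dd^cg_\eps(s_0)+O(\eps^4\varrho^{-3}),\qquad\omega=\omega_{\rm fl}+O(\varrho),\qquad dd^cg_\eps(s_0)=O(\eps^4\varrho^{-4}).$$
Expanding the cubes, we find
$$\omega'^3-\omega^3=\omega_{\rm mod}^3-\omega_{\rm fl}^3+O(\eps^4\varrho^{-3})=O(\eps^4\varrho^{-3}).$$

In both regions, therefore,
\begin{equation}\label{approx}
\omega'=\omega_{\rm mod}+O(\varrho),\qquad\omega^3=(1+h_\eps)\,\omega'^3,\qquad h_\eps=O(\eps^4\varrho^{-3}).
\end{equation}
The bound on $h_\eps$ holds on all of $F$, and $h_\eps=0$ outside $F$. We conclude that $\omega'$ is a K\"ahler metric satisfying ii) and iii). It also satisfies iv). This is clear where $\rho\ge2\eps$. Where $\rho\le3\eps$, write $\kappa$ in the coordinates \eqref{rescaled} at the source and $z/\eps$ at the target. All its derivatives are then bounded, because $z_3\circ p-\xi_3$ is smooth on $Y$ and vanishes on $E$.

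\smallskip\noindent
\emph{Step 3: a barrier.}
Let $\Delta'$ be the Laplacian of $\omega'$, and put
$$W_0=\varrho^{-1}(1+\varrho)^{-3},\qquad W_2=\varrho^{-3}(1+\varrho)^{-4}.$$
We construct a function $b$ on $Y$ such that
\begin{equation}\label{barrier}
0<b\le CW_0,\qquad\Delta'b\le-cW_2 .
\end{equation}
On functions of $y=(s_0^2+\eps^4)^{1/2}$, the Laplacian of $\omega_{\rm mod}$ is $4y^{-1}\partial_y(y^2-\eps^4)\partial_y$. It sends $y^{-1/2}$ to $-y^{-3/2}-3\eps^4y^{-7/2}$. Let $b_1=\sum\chi_\lambda(s_\lambda^2+\eps^4)^{-1/4}$. On the balls of Step 2 we have $b_1=y^{-1/2}(1+O(\varrho))$. By \eqref{approx}, $\Delta'b_1\le-y^{-3/2}+C\varrho^{-2}$ there. Consequently
$$\Delta'b_1\le-c\varrho^{-3}+C_1\ \text{ on }F,\qquad b_1=0\ \text{ outside }F .$$

The manifold $Z$ is Ricci-flat with Euclidean volume growth. Its Green function is thus at most $C\dist^{-4}$ \cite{LY}, and its balls of radius $s$ have volume at most $Cs^6$. Let $R=(\sigma^2+|\zeta|^2)^{1/2}$. The Green potential $b_2$ of $R^{-7}$ is then invariant, with $0<b_2\le CR^{-4}$ and $\Delta b_2=-R^{-7}$. Extend $\kappa$ by the identity outside $U$. Where $\rho\ge2\eps$ we have $\Delta'\kappa^*b_2=\Delta b_2+O(\eps^4\varrho^{-4})$, with no error outside $F$. Where $\rho\le2\eps$, property iv) applied to $db_2$ gives $|\Delta'\kappa^*b_2|\le C/\eps$. So on $F$
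$$\Delta'\kappa^*b_2\le-R^{-7}+C\eps^2\varrho^{-3}.$$
Choose $C_2$ with $C_2R^{-7}\ge C_1$ on $U$. For small $\eps$, the function $b=b_1+C_2\kappa^*b_2$ satisfies \eqref{barrier}.

\smallskip\noindent
\emph{Step 4: the Monge--Amp\`ere equation.}
Put $\|v\|_{\rm I}=\sup W_0^{-1}|v|_{2,x}$ and $\|h\|_{\rm II}=\sup W_2^{-1}|h|_{0,x}$. Given $h$, solve $\Delta'v=h$ with Dirichlet conditions on an exhaustion of $Y$. By \eqref{barrier} and the maximum principle, we get in the limit a solution on $Y$ with $|v|\le C\|h\|_{\rm II}W_0$. It is the only solution tending to $0$ at infinity. Since $\ell^2W_2\le W_0$, the Schauder estimate gives $\|v\|_{\rm I}\le C\|h\|_{\rm II}$.

The equation $(\omega'+dd^cv)^3=\omega^3$ reads
$$\tfrac14\Delta'v=h_\eps-\mathcal N(v),\qquad\mathcal N(v)=\frac{3\,\omega'\wedge(dd^cv)^2+(dd^cv)^3}{\omega'^3}.$$
We have $\|h_\eps\|_{\rm II}\le C\eps^4$, together with
$$\ell^{-2}W_0\le C\eps^{-3},\qquad(\ell^{-2}W_0)^2\le C\eps^{-3}W_2 .$$
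On a ball $\|v\|_{\rm I}\le C'\eps^4$, it follows that $\|\mathcal N(v)-\mathcal N(v')\|_{\rm II}\le C\eps\|v-v'\|_{\rm I}$. The contraction principle gives a $\tau$-invariant solution with $\|v\|_{\rm I}\le C\eps^4$. Differentiating the equation and applying Schauder estimates, we get $v=O(\eps^4W_0)$. Hence $dd^cv$ is both $O(\eps)$ and $O(\mu)$, and $\omega_\eps=\omega'+dd^cv$ has all the stated properties.
\end{proof}

For fixed $\eps$, the functions $\ell$ and $\sigma$ are comparable. So iii) shows that $(Y_a,\omega_\eps)$ is QALE, with models $\C\times X$ and $\C^3$.

\section{$L^2$ cohomology of $M$}

\subsection{The cohomology of $M$}
Let $\cH_a'$ be the pull-back by $p$ of the space of harmonic forms on $\Sigma_a$. Its elements are smooth on $U_a$ and on $F_a$, and they represent $H^*(U_a)$. Let $\vartheta_a$ be a Thom form of $E_a$ supported in $\{\rho_a<\rho_0/2\}$. Since $\tau$ is antiholomorphic, we may assume that $\tau^*\vartheta_a=-\vartheta_a$. Put $\cH_a''=\vartheta_a\wedge\cH_a'$.

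The domain $F_a$ retracts onto $E_a$, and $\vartheta_a$ has integral $-2$ on the fibres of $E_a\to\Sigma_a$. By the Leray--Hirsch theorem,
\begin{equation}\label{LH}
H^*(F_a)\simeq\cH_a'\oplus\cH_a'' .
\end{equation}

\begin{prop}\label{topology}
Let $H^*(\Sigma_a)^-$ be the $(-1)$-eigenspace of $\tau$. Then
$$H^k(M)\simeq H^k(X)^K\oplus\bigoplus_aH^{k-2}(\Sigma_a)^- .$$
If at least two of the $\Sigma_a$ are nonempty, $M$ is simply connected.
\end{prop}

\begin{proof}
Let $T=\bigcup T_a$, and let $T'$ be the union of the tubes of $\cO$. The pairs $(M,T)$ and $(\cO,T')$ have the same relative cohomology. This gives an exact sequence
$$\cdots\to H^k(\cO)\to H^k(M)\oplus H^k(T')\to H^k(T)\to\cdots .$$
By \eqref{LH}, $H^k(T)=H^k(T')\oplus\bigoplus_aH^{k-2}(\Sigma_a)^-$. The classes in the second summand have representatives that extend by zero to $M$. So the map to $H^k(T)$ is onto in every degree. Since $H^k(\cO)=H^k(X)^K$, the formula follows.

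The fixed sets in $\R^3\times X$ have codimension $4$, so their complement is simply connected. Its quotient by $K$ has fundamental group $K$, and it is the complement in $M$ of a submanifold of codimension $2$. Hence $K$ surjects onto $\pi_1(M)$. If $\Sigma_a\ne\emptyset$, a small loop around $\{\xi_1=0\}$ in the chart \eqref{coord} represents $\iota_a$, and it bounds a disc in $M$. Any two of the $\iota_a$ generate $K$, which proves the second assertion.
\end{proof}

\subsection{The range of $d$ is almost closed}
Call a metric on $M$ \emph{admissible} if it is quasi-isometric to the metric of $\cO$ outside the tubes, and to a product metric of $\R\times F_a$ on each $T_a$. Such a metric is complete. The function $r$ is Lipschitz for it, because $\sigma=1$ on the tubes and $\zeta^2$ is holomorphic on $Y_a$.

\begin{prop}\label{hardyM}
Give $M$ an admissible metric, and let $w$ be as in \eqref{weights}. Every closed $L^2$ form $\alpha$ can be written $\alpha=d\beta$ with
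$$\|wr^{-1}\beta\|\le C\|w\alpha\| .$$
\end{prop}

\begin{proof}
On the $a$-th tube, $r$ and $w$ are uniformly comparable to the functions of $t=t_a$ used in \eqref{hardy1}. The operators of Lemma \ref{kunneth} are therefore uniformly bounded for the weights $w$ and $w/r$. All the constructions below are equivariant, so they descend to the quotients.

We first modify $\alpha$ so that it comes from $\cO$. Apply Lemma \ref{kunneth} on $\R\times F_a$, with $\cH=\cH_a'\oplus\cH_a''$. We get $\alpha=H\alpha+dP\alpha$, where $H\alpha=h_0(t)+dt\wedge h_1(t)$ is closed. Thus $h_0$ is constant, and it vanishes because it is in $L^2$. Write $h_1=h'+h''$ according to \eqref{LH}, and put
$$\beta_1=\chi(2\rho_a/\rho_0)\,P\alpha+\int_0^th''(s)\,ds$$
on each tube, with $\beta_1=0$ elsewhere. By \eqref{hardy1}, $\|wr^{-1}\beta_1\|\le C\|w\alpha\|$. The integral term is supported in $\{\rho_a<\rho_0/2\}$, and its differential is $dt\wedge h''$. So $\alpha_1=\alpha-d\beta_1$ satisfies
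$$\|w\alpha_1\|\le C\|w\alpha\|,\qquad\alpha_1=dt\wedge h'(t)\ \text{ on }\{\rho_a\le\rho_0/2\}.$$
The forms in $\cH_a'$ are smooth on $U_a$ as well as on $F_a$, and all norms on $\cH_a'$ are equivalent. Hence $\alpha_1$ is also a closed $K$-invariant form on $\R^3\times X$, with a comparable weighted norm.

By Lemma \ref{product}, $\alpha_1=d\beta'$ on $\R^3\times X$, with $\|wr^{-1}\beta'\|\le C\|w\alpha\|$.

Finally we modify $\beta'$ so that it lifts to $M$. Apply Lemma \ref{kunneth} on the smaller tube $\R\times\{\rho_a\le\rho_0/2\}\subset\R\times Z_a$, with $\cH=\cH_a'$. Call the resulting operators $H'$ and $P'$. Since $P'\alpha_1=0$, we have $dP'\beta'=\beta'-H'\beta'$. Let $\chi_a=\chi(8\rho_a/\rho_0)$ and
$$\beta_2=\beta'-\sum_ad(\chi_aP'\beta').$$
Then $d\beta_2=\alpha_1$, and on the smaller tube
$$\beta_2=(1-\chi_a)\beta'+\chi_aH'\beta'-d\chi_a\wedge P'\beta' .$$
Near the singular set, $\beta_2=H'\beta'$ has the form $h_2(t)+dt\wedge h_3(t)$, with values in $\cH_a'$ and with $dh_2/dt=h'$. So $\beta_2$ defines a form on $M$ with $d\beta_2=\alpha_1$ and $\|wr^{-1}\beta_2\|\le C\|w\alpha\|$. We take $\beta=\beta_1+\beta_2$.
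\end{proof}

Take $\delta=0$ and use \eqref{cutoff}. We obtain $\HH^k(M)=\{0\}$ for every admissible metric. We also see that every closed compactly supported form is exact. The metric constructed in the next section is admissible, so this proves Theorem \ref{L2}.

\section{QALE metrics with holonomy $G_2$}

\subsection{Superposition of the three metrics}
Let $\varrho_a,\ell_a,\mu_a$ be the functions of Proposition \ref{kahler} for $Y_a$, and put $\ell=\min(\sigma,\varrho_1,\varrho_2,\varrho_3)\ge\eps$. Replace $\omega$ by $\omega_\eps$ in \eqref{CY}. By Proposition \ref{kahler} i), this gives an invariant torsion-free $G_2$-structure $\vp_a$ on $\R\times Y_a$, with $4$-form $\psi_a=\Theta(\vp_a)$. The differences
$$\dot\vp_a=\vp_a-\vp_0,\qquad\dot\psi_a=\psi_a-\psi_0$$
are closed $K$-invariant forms on $\{\rho_a>0\}\subset\R^3\times X$. They are $O(\mu_a)$ where $\rho_a\ge\eps$. We define closed forms on $M$ by
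\begin{align*}
\vp&=\vp_0+\sum_a\dot\vp_a,&\psi&=\psi_0+\sum_a\dot\psi_a&&\text{where all }\rho_a\ge2\eps,\\
\vp&=\vp_a+\kappa_a^*\sum_{b\ne a}\dot\vp_b,&\psi&=\psi_a+\kappa_a^*\sum_{b\ne a}\dot\psi_b&&\text{on }T_a .
\end{align*}
Here $\kappa_a$ acts trivially on $t_a$. The two definitions agree where both apply.

The curves $\Sigma_a$ are compact and disjoint, so
\begin{equation}\label{far}
\max(\rho_a,\rho_b)\ge cr,\qquad\text{and hence}\qquad\min(\mu_a,\mu_b)\le C\eps^4r^{-4}\qquad(a\ne b).
\end{equation}
By Proposition \ref{kahler} iv), it follows that
\begin{equation}\label{ontube}
\vp-\vp_a=O(\eps^4r^{-4}),\qquad\psi-\psi_a=O(\eps^4r^{-4})\qquad\text{on }T_a .
\end{equation}
Outside the tubes, $\vp-\vp_0$ and $\psi-\psi_0$ are $O(\eps^4)$. So for small $\eps$ the form $\vp$ is positive and its metric is admissible. This metric has bounded geometry at scale $\ell$, and $\vp,\psi=O(1)$, uniformly in $\eps$.

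\begin{lem}\label{error}
The form $e=*(\Theta(\vp)-\psi)$ satisfies
$$\|re\|\le C\eps^6,\qquad e=O\big(\eps^{15/2}\,r^{-4}\,\ell^{-7/2}\big).$$
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{bilinear}
e=O\Big(\eps^4r^{-4}\sum_a\mu_a\Big).
\end{equation}
Fix a large constant $L$. Where $\rho_a\le L\eps$, the function $\mu_a$ is bounded below, and \eqref{bilinear} follows from \eqref{ontube}. Where all $\rho_a\ge L\eps$, the forms $\dot\vp_a$ are small. There $\Theta(\vp)-\psi=S(\dot\vp_1,\dot\vp_2,\dot\vp_3)$, with
$$S(x_1,x_2,x_3)=\Theta\Big(\vp_0+\sum_ax_a\Big)-\Theta(\vp_0)-\sum_a\big(\Theta(\vp_0+x_a)-\Theta(\vp_0)\big).$$
The smooth map $S$ vanishes whenever two of its arguments vanish. By Taylor's formula, it is a sum of terms bilinear in $(x_a,x_b)$, $a\ne b$, with coefficients smooth in $(x_1,x_2,x_3)$. So $e=O(\sum_{a\ne b}\mu_a\mu_b)$, and \eqref{far} gives \eqref{bilinear}.

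Next, $\ell^{7/2}\mu_a\le\eps^4\varrho_a^{-2}\ell_a^{3/2}\le\eps^{7/2}$, which gives the pointwise bound. The metrics $\omega_\eps$ and $\omega$ have the same volume form, so
$$\int_{Y_a}\mu_a^2\le C\Big(\eps^4+\eps^8\int_\eps^1s^{-8}s^3\,ds+\eps^8\int_1^\infty s^{-8}s^5\,ds\Big)\le C\eps^4 .$$
Since $r^2\ge1+t_a^2$, we conclude that $\|re\|^2\le C\eps^{12}\int_\R(1+t^2)^{-3}dt$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Lemma \ref{error} gives $\|e\|_*\le C\eps^6$. Hence Proposition \ref{perturb} applies for all small $\eps$. We obtain a torsion-free $G_2$-structure $\tilde\vp=\vp+\eta$ with $|\eta|\le C\eps^{5/2}$. Its metric is admissible, and in particular complete. We now fix $\eps$ and allow constants to depend on it. Then $\ell$ is comparable to $\sigma$.

\subsubsection{Decay of the correction}
We use the metric of $\vp$. Let $w$ be as in \eqref{weights}. By Proposition \ref{hardyM}, $\eta=d\beta$ with $\|wr^{-1}\beta\|\le C\|w\eta\|$. Since $w$ is bounded, \eqref{cutoff} shows that
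$$d(w^2\beta)=w^2\eta+2w\,dw\wedge\beta$$
belongs to $B^3(M)$. By Proposition \ref{perturb} ii), it is orthogonal to $\eta-e-q$. We have $|q|\le\frac14|\eta|$ and $|dw|\le C\delta w/r$, so
$$\|w\eta\|^2\le\Big(\|we\|+\tfrac14\|w\eta\|\Big)\|w\eta\|+C\delta\big(\|w\eta\|+\|we\|\big)\|w\eta\| .$$
Fix $\delta\in(0,\frac14]$ with $C\delta\le\frac14$. Then $\|w\eta\|\le3\|we\|\le3\|re\|$. Letting $N\to\infty$, we find that $r^\delta\eta\in L^2$. Proposition \ref{perturb} iii) and Lemma \ref{error} now give
\begin{equation}\label{decay}
\eta=O\big(r^{-\delta}\sigma^{-7/2}\big).
\end{equation}

\subsubsection{The metric is QALE}
Extend the ALE chart to a proper $K$-equivariant map $X\to\R^4/\Gamma_0$. Together with the blow-down, it defines $\pi:M\to\R^7/\Gamma$. By (H1), the singular set of $\R^7/\Gamma$ is the image of $\R^3$. So the function $\nu$ of Definition \ref{qale} is comparable to $\sigma$, and $1+|\pi|$ is comparable to $r$. Let $x=(t,y)\ne0$, and work far out in a narrow cone around $x$. There are three cases.
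\begin{enumerate}
\item If $y\ne0$, the stabilizer is trivial and $\sigma$ is comparable to $r$. The form $\vp$ differs from a flat structure by $O(r^{-4})$.
\item If $y=0$ and $t$ lies on no axis, the stabilizer is $\Gamma_0$. The region is an open subset of $\R^3\times X$, on which $\vp-\vp_0=O(r^{-4})$.
\item If $y=0$ and $t$ lies on the $a$-th axis, the stabilizer is the preimage of $\{1,\iota_a\}$ in $\Gamma$. The region is an open subset of $\R\times Y_a$, on which $\vp-\vp_a=O(r^{-4})$. If $\Sigma_a=\emptyset$, we take $Y_a=Z_a/\iota_a$ and $\vp_a=\vp_0$.
\end{enumerate}
Together with \eqref{decay}, these are the conditions of Definition \ref{qale}.

\subsubsection{The holonomy}
Suppose that two of the $\Sigma_a$ are nonempty. Then $M$ is simply connected, by Proposition \ref{topology}. If its holonomy group is not $G_2$, it is $\{1\}$, $\SU(2)$ or $\SU(3)$, and $M$ has a parallel unit vector field \cite{Br1}, \cite[Theorem 10.2.1]{J}.

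Pull this field back to the far part of the connected cone $\{|y|>|t|\}\subset\R^7$, on which $\Gamma$ acts freely, and rescale. The rescaled metrics converge to the Euclidean metric in $C^\infty_{\rm loc}$. A subsequence of the rescaled unit fields therefore converges to a constant $\Gamma$-invariant unit vector. But $\Gamma$ fixes no nonzero vector of $\R^3$ or of $\R^4$. So the holonomy group is $G_2$. \qed

\subsection{The case where $\Gamma=Q_8\times\Z_m$}
We now prove Corollary \ref{examples}. Choose a $K$-invariant set $\mathcal P\subset\R^3\setminus\{0\}$ consisting of
\begin{itemize}
\item $2$ points on the first axis,
\item $4n$ points on the second axis,
\item $\frac{m-1}2-n$ orbits of $4$ points lying on no axis.
\end{itemize}
It has $2m$ elements. Let $X$ be the Gibbons--Hawking space \cite{GH} defined by
$$V=\sum_{x'\in\mathcal P}\frac1{2|x-x'|},\qquad d\theta=*dV,\qquad\omega_a=dx_a\wedge\theta+V\,dx_b\wedge dx_c .$$
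It is a circle bundle over $\R^3\setminus\mathcal P$ with connection $\theta$, completed by one point over each point of $\mathcal P$. It is simply connected and ALE, with $\Gamma_0=\Z_{2m}$.

\subsubsection{The action of $K$}
The base $\R^3\setminus\mathcal P$ is simply connected, and $K$ preserves $*dV$. So each element of $K$ lifts to a bundle automorphism preserving $\theta$. The lift is determined by its action on the fibre over $0$, which can be any rotation. We let $\iota_1$ act on this fibre by $+1$, and $\iota_2,\iota_3$ by $-1$. By uniqueness, these lifts form an action of $K$. It extends isometrically to $X$ and acts on the $\omega_a$ as required. A point fixed by $K$ would lie over $0$, where $\iota_2$ has no fixed point. Thus (H2) holds.

The curve $\Sigma_a$ lies over the $a$-th axis. The set $\mathcal P$ cuts this axis into intervals, and over each of them $\iota_a$ acts on the fibres by a constant sign. This sign changes at each point of $\mathcal P$. Indeed, the point of $X$ above it is fixed, and near it the preimage of the axis is a union of two transverse discs. Exactly one of them lies in the smooth curve $\Sigma_a$. We conclude that:
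\begin{itemize}
\item $\Sigma_1$ is a single sphere, whose orientation is reversed by $\tau$;
\item $\Sigma_2$ consists of $2n$ spheres, exchanged in pairs by $\tau$;
\item $\Sigma_3$ is empty.
\end{itemize}
In particular, $K$ acts freely outside a compact set.

\subsubsection{The group at infinity}
Let $V_0=m/|x|$. The barycentre of $\mathcal P$ is $0$, so $V-V_0$ decays like $|x|^{-3}$. Radial integration from infinity gives a $K$-invariant primitive $\theta_1$ of $*d(V-V_0)$ with the same decay. Outside a compact set, the pair $(V_0,\theta-\theta_1)$ defines a $K$-invariant flat metric. It identifies the end of $X$ with the end of $\mathbf H/\Z_{2m}$, and this is an ALE chart. In this chart the circle acts by right multiplication, and the projection to $\R^3$ is a multiple of $y\mapsto yi\bar y$.

Thus $\iota_a$ is induced by a map $y\mapsto q_ay\zeta_a$, with $(q_1,q_2,q_3)=(i,j,k)$ and $\zeta_a\in\C$ of modulus $1$. This proves (H1). Since $\iota_a^2=1$, we have $\zeta_a^{4m}=1$. As $m$ is odd, $\zeta_a$ equals $1$ or $i$ modulo the $2m$-th roots of unity. The map $y\mapsto q_ayi$ fixes a plane, and $K$ acts freely at infinity, so the second case does not occur. Hence $\Gamma=\Gamma_m$.

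Theorem \ref{main} now gives a simply connected QALE manifold $M_{m,n}$ with holonomy $G_2$, asymptotic to $\R^7/\Gamma_m$.

\subsubsection{The Betti numbers}
The reduced homology of $X$ lies in degree $2$. It is spanned by the spheres lying over arcs that join two points of $\mathcal P$. The group $K$ commutes with the circle action, so $H_2(X)$ is the sum-zero hyperplane in the permutation representation $\R^{\mathcal P}$. The set $\mathcal P$ has $1+n+\frac{m-1}2$ orbits. Therefore
$$\dim H^2(X)^K=\frac{m-1}2+n .$$
In the formula of Proposition \ref{topology}, $\Sigma_1$ contributes one class of degree $4$. The curve $\Sigma_2$ contributes $n$ classes of degree $2$ and $n$ classes of degree $4$. So $b_2=\frac{m-1}2+2n$ and $b_4=n+1$, and the other Betti numbers of positive degree vanish. \qed

\end{document}
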